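# The Chen–Hacon characterization of abelian varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normal projective variety of maximal Albanese dimension with $P_2=1$, over an algebraically closed field of any characteristic $p>0$, is birational to an abelian variety. No ordinarity or separability is assumed. The proof rests on a linearity theorem for cohomological support loci that also holds on supersingular abelian varieties.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. For a normal projective variety $X$ over $k$, put $P_m(X)=h^0(X,mK_X)$. We say that $X$ has *maximal Albanese dimension* if its Albanese morphism is generically finite onto its image.

Over $\mathbb C$, Chen and Hacon [CH] proved that a smooth projective variety of maximal Albanese dimension with $P_2=1$ is birational to an abelian variety. The condition $P_1=1$ does not suffice, even for surfaces. In characteristic $p$ the following was known.

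* Hacon, Patakfalvi and Zhang [HPZ] proved the non-effective statement, in which $\kappa(X)=0$ replaces $P_2(X)=1$.
* The effective statement for surfaces was treated by Ferrari [Fe] and by Baudin and Martin [BM].
* In higher dimension, Baudin [B4, Theorem B] showed that if $P_2(X)=1$ and $\operatorname{Alb}X$ has no supersingular factor, then the Albanese morphism is surjective and generically purely inseparable. He obtains birationality under the further hypothesis $P_p(X)\le p-1$. He predicts that separability should follow from $P_2(X)=1$ for every $p$ [B4, remark after Theorem A].

We remove both extra hypotheses.

**Theorem A.** *Let $X$ be a normal projective variety over $k$ of maximal Albanese dimension. If $P_2(X)=1$, then the Albanese morphism of $X$ is birational.*

This confirms Baudin's prediction for projective varieties. Write $S^0(X,\omega_X)$ for the stable image of the Cartier operator on $H^0(X,\omega_X)$.

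**Corollary B.** *A smooth projective variety $X$ over $k$ is birational to an ordinary abelian variety if and only if $S^0(X,\omega_X)\neq0$, $P_2(X)=1$ and $b_1(X)=2\dim X$.*

We also obtain a nonvanishing theorem in the style of Ein and Lazarsfeld [EL].

**Theorem C.** *Let $a:X\to A$ be a morphism from a normal projective variety to an abelian variety, generically finite onto its image. Let $A_0$ be the largest abelian subvariety stabilizing $a(X)$. Then $H^0(X,\omega_X\otimes a^*P)\ne0$ for every $P\in\operatorname{Pic}^0(A/A_0)$.*

The case $P=\mathcal O$ is due to Baudin [B1], and related results under ordinarity hypotheses are in [B3].

**Method.** The key idea of [HPZ] is that the Fourier–Mukai transform of a Cartier module has support stable under multiplication by $p$. When this support is finite, the module is controlled by a homogeneous bundle, which an isogeny trivializes. There are two obstacles to making this effective.

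First, on a supersingular abelian variety over $\overline{\mathbb F}_p$ every subvariety is periodic under $p$, so stability does not force linearity. In §3 we choose a Cartier module that lifts to Witt vectors, and deduce linearity from $\ell$-adic generic vanishing.

Second, an isogeny destroys the bound on $P_2$. In §4 we instead use the algebra structure of the homogeneous bundle, which needs only products of two canonical forms.

## 2. Cartier modules

### 2.1. The Fourier–Mukai transform

Let $A$ be an abelian variety with dual $\hat A$ and Poincaré bundle $\mathcal P$. Write $P_\alpha$ for the line bundle given by $\alpha\in\hat A$, and $F$ for the absolute Frobenius. For a coherent sheaf $M$ on $A$, put
$$V^0(M)=\{\alpha: H^0(M\otimes P_\alpha)\ne0\},\qquad \Phi(M)=R\mathcal Hom\bigl(Rp_{\hat A*}(p_A^*M\otimes\mathcal P),\mathcal O_{\hat A}\bigr).$$
The functor $\Phi$ is an anti-equivalence of bounded derived categories with the following properties [Mu, B1].

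* For a sheaf $M$, the complex $\Phi(M)$ lies in degrees $\le0$, and $\operatorname{Supp}\mathcal H^0\Phi(M)=V^0(M)$.
* We have $\Phi(P_{-\alpha})=k(\alpha)$. Homogeneous bundles correspond to sheaves of finite length.
* For a homomorphism $f$ we have $\Phi\circ Rf_*=L\hat f^*\circ\Phi$. Also $\Phi\circ F_*=V^*\circ\Phi$, where the absolute Verschiebung $V$ is finite and flat and acts on closed points as multiplication by $p$.

A *Cartier module* is a coherent sheaf $M$ with a map $C:F_*M\to M$. The map $C$ induces $\Phi(M)\to V^*\Phi(M)$. The generic vanishing theorem of Hacon and Patakfalvi ([HP, Corollary 3.1.4], [B1]) states that
$$\varinjlim_e V^{e*}\mathcal H^i\Phi(M)=0\qquad(i\neq0).$$
Hence $\Lambda(M)=\varinjlim_e V^{e*}\mathcal H^0\Phi(M)$ is an exact contravariant functor of $M$. It vanishes exactly when $C$ is nilpotent. The same holds with $F^s$ in place of $F$.

Following [HPZ], let $N=N(M)$ be the image of $\mathcal H^0\Phi(M)$ in $\Lambda(M)$. Then $N\subset V^*N$ and $\Lambda(M)=\bigcup_e V^{e*}N$. In particular, $V$ maps associated points of $N$ to associated points of $N$. For a homogeneous bundle $\mathcal E$,
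$$\varprojlim_e\operatorname{Ext}^i(\mathcal E,F^e_*M)=\varprojlim_e\operatorname{Ext}^i(V^{e*}N,\Phi\mathcal E).\tag{1}$$

Define the *stable support*
$$Z(M)=p^e\operatorname{Supp}N\subset V^0(M)\qquad(e\gg0).$$
Multiplication by $p$ permutes the irreducible components of $Z(M)$. Each of them is a component of $\operatorname{Supp}N$, so its generic point is associated to $N$.

If $M_1$ is a subquotient of $M$, then $N(M_1)$ is a subquotient of $N(M)$, so $Z(M_1)\subset Z(M)$. Dividing $M$ by a nilpotent submodule does not change $Z(M)$.

### 2.2. The module attached to a variety

Let $X$ be normal and projective of dimension $n$, and let $a:X\to A$ be generically finite onto its image. Let $X\to Y\xrightarrow{b}A$ be the Stein factorization.

The parameter test module $\tau$ is the smallest nonzero Cartier submodule of $\omega_Y$ (see [BST]). It equals $\omega_Y$ on the smooth locus. For every nonzero ideal $I\subset\mathcal O_Y$,
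$$C^e(F^e_*(I\tau))=\tau\qquad(e\gg0).\tag{2}$$
Put $M_X=b_*\tau\subset a_*\omega_X$. By (2), a coherent Cartier module on $A$ consisting of rational $n$-forms on $X$ contains $M_X$ as soon as it agrees with $M_X$ at the generic point of $a(X)$.

Since $C$ acts bijectively on $H^n(M_X)=H^n(\omega_Y)=k$, formula (1) gives
$$0\in Z(M_X).\tag{3}$$

The next lemma replaces Hodge symmetry. Arguments of this kind appear in [Pa] and [B4].

**Lemma 2.1.** *Let $T\subset\hat A$ be an abelian subvariety and $f:A\to B=\hat T$ the dual map. Let $Y_\zeta$ be the fibre of $Y$ over the generic point $\zeta$ of $f(a(X))$. For $Q\in\hat A$ of finite order prime to $p$, the following are equivalent.*

1. *$N(M_X)$ has an associated point in $Q+T$.*
2. *The variety $a(X)$ is stable under $\ker f$, and $P_Q$ is trivial on $Y_\zeta$.*

*In particular, the first condition holds for $Q$ if and only if it holds for $-Q$.*

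*Proof.* Write $M=M_X$ and $c=\operatorname{codim}T=\dim\ker f$. Choose $s\geq 1$ with $p^sQ=Q$. Then $M\otimes P_Q$ and $\mathcal R=R^cf_*(M\otimes P_Q)$ are Cartier modules for $F^s$.

Apply $\Phi Rf_*=L\hat f^*\Phi$, together with generic vanishing for every $R^if_*(M\otimes P_Q)$. Up to translation by $Q$, this gives
$$\Lambda(\mathcal R)=\mathcal Tor_c(\Lambda(M),\mathcal O_{Q+T}).$$
By the Koszul resolution, this sheaf is locally $\mathcal Hom(\mathcal O_{Q+T},\Lambda(M))$. It is nonzero exactly when some $V^{se*}N(M)$ has an associated point in $Q+T$. By flatness of $V$, this is equivalent to the first condition.

The functor $R^cf_*$ is right exact, so the Cartier map of $\mathcal R$ is surjective. Thus the first condition is equivalent to $\mathcal R\ne0$.

Suppose $\mathcal R_\zeta=0$, and let $I=\operatorname{Ann}\mathcal R$. The map $R^cf_*(IM\otimes P_Q)\to\mathcal R$ has image $I\mathcal R=0$. By (2) and right exactness, $\mathcal R=0$. So the first condition is equivalent to $H^c(Y_\zeta,\tau\otimes P_Q)\neq0$.

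This requires $\dim Y_\zeta=c$, which means that $a(X)$ is stable under $\ker f$. In that case the group is dual to $H^0(Y_\zeta,P_{-Q})$, because $\omega_Y/\tau$ is supported in codimension at least two. A torsion line bundle on $Y_\zeta$ has a nonzero section exactly when it is trivial. ∎

## 3. Linearity

In this section $k=\overline{\mathbb F}_p$, and $a:X\to A$ is as in §2.2.

**Theorem 3.1.** *There is a Cartier module $M'$ with $M_X\subset M'\subset a_*\omega_X$ such that every irreducible component of $Z(M')$ is the translate of an abelian subvariety by a point of order prime to $p$.*

### 3.1. Results used

**(I) Witt canonical sheaves** ([Il], [B2, §2.2], [B3, §2]). On a smooth $n$-fold, put $W_j\omega=W_j\Omega^n$ and $W\omega=\varprojlim W_j\omega$. These sheaves carry compatible Cartier operators, and they have trace maps for finite morphisms.

For a coherent $W_j\mathcal O$-module $M$ with a Cartier operator, write $M^{\rm perf}=\varprojlim_eF^e_*M$. The operator $C$ is bijective on $W\omega$, and there is an exact sequence
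$$0\to W\omega\xrightarrow{p}W\omega\to\omega^{\rm perf}\to0.\tag{4}$$
The images $C^e(F^e_*M)$ stabilize, so perfection is exact on sections over affine opens. Every descending chain of Cartier submodules of $M$ becomes stationary after perfection [BB].

**(II) Witt Grauert–Riemenschneider vanishing** (Baudin [B2]). If $h$ is a proper generically finite morphism of varieties with smooth source, then a power of $p$ kills $R^ih_*W\omega$ for all $i>0$.

**(III) Twisted Lang–Weil** (Hrushovski; see [Va, Theorem 0.1]). Let $\varphi$ be a dominant rational self-map of a geometrically irreducible variety over $\mathbb F_q$. For $j\gg0$ there is a $k$-point $x$ with $\varphi(x)=\mathrm{Frob}_q^j(x)$.

**(IV) Rigidity** (Esnault–Kerz [EK, Main Theorem], with their prime equal to our $p$). Let $\theta$ be an automorphism of a finite free $\mathbb Z_p$-module $\Delta$. Assume that $\theta$ is rationally semisimple and that its eigenvalues are Weil numbers of the same nonzero weight. Then every nonempty $\theta$-stable closed subset of $\operatorname{Spm}(\mathbb Z_p[[\Delta]]\otimes\overline{\mathbb Q}_p)$ contains a character of finite order.

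**(V) $\ell$-adic generic vanishing** (Weissauer [We]; [FFK, Theorem 2.16]). Let $\mathcal K$ be a perverse $\overline{\mathbb Q}_\ell$-sheaf on $A$ defined over a finite field, where $\ell\ne p$, and let $c\ge1$. There are finitely many pairs $(A_j,\mathcal L_j)$, consisting of an abelian subvariety of dimension at least $c$ and a rank one local system of finite order on $A$, with the following property. If $\mathcal L$ has rank one and finite order, and $H^i(A,\mathcal K\otimes\mathcal L)\ne0$ for some $|i|\ge c$, then $\mathcal L|_{A_j}\cong\mathcal L_j|_{A_j}$ for some $j$.

The cited theorem is the case $c=1$, and the general case follows by induction on $\dim A$. Indeed, the case $c=1$ gives $\mathcal L=\mathcal L_j\otimes f^*\mathcal L'$ with $f:A\to A/A_j$. The complex $Rf_*(\mathcal K\otimes\mathcal L_j)$ has perverse amplitude in $[-\dim A_j,\dim A_j]$, and the induction hypothesis applies to its perverse cohomology sheaves.

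### 3.2. Construction of $M'$

We use an equivariant version of the construction in [B3, §3]. By de Jong [dJ], there is an alteration $\pi:X'\to X$ with $X'$ smooth and projective, and a finite group $G$ acting faithfully on $X'$ over $X$, such that $k(X')^G/k(X)$ is purely inseparable.

We may replace $X$ by its normalization in $k(X')^G$. Indeed, the trace on canonical sheaves along a finite purely inseparable map is generically surjective. Its kernel is nilpotent, since a power of $C$ factors through it. So the trace of a suitable module upstairs is a suitable module for $X$. Assume therefore that $k(X')^G=k(X)$.

Put $h=a\pi$. On the étale site of $A$, define
$$\mathcal W_j=(h_*W_j\omega_{X'})^G,\qquad \mathcal W=(h_*W\omega_{X'})^G=\varprojlim_j\mathcal W_j^{\rm perf}.$$
Let $M'$ be the stable image of $C$ on $\operatorname{im}(\mathcal W_j\to\mathcal W_1)$, for $j\gg0$. By (I), it is independent of $j$, and the system $\mathcal W_j^{\rm perf}(U)$ is Mittag-Leffler for every affine $U$ étale over $A$. Together with (4), this gives
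$$\mathcal W(U)/p=M'^{\,\rm perf}(U).\tag{5}$$
The modules $\mathcal W(U)$ are $p$-torsion-free and $p$-adically complete. The Mittag-Leffler property also shows that $\mathcal W$ and $h_*W\omega_{X'}$ have no higher cohomology on affine opens.

Sections of $M'$ are invariant forms on $X'$, hence rational forms on $X$. We check that they are regular. Let $X^\circ$ be a smooth open subset, with complement of codimension at least two, over which $\pi$ is finite. For a local section $w$ of $\mathcal W$, the trace $\operatorname{Tr}_\pi w$ is regular on $X^\circ$ and equals $|G|\,w$ generically. By (4), a Witt form that is generically divisible by $p$ is divisible by $p$. Hence $w$ descends to a regular Witt form on $X^\circ$. By (5), $M'\subset a_*\omega_X$.

At the generic point of $a(X)$ the cover $\pi$ is étale, so $M'=a_*\omega_X$ there. Thus $M_X\subset M'$.

### 3.3. Cohomology modulo $p$

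Put $N=N(M')$, and let $\Sigma$ be a component of $Z(M')$ of codimension $c$. We may assume $c\geq1$.

Call $Q\in\Sigma$ *good* if it has order prime to $p$ and the following hold at every point $p^iQ$, $i\ge0$: the support of $N$ has codimension $c$, and both $N$ and $V^*N/N$ have projective dimension at most $c$.

Good points are dense in $\Sigma$. To see this, choose $s\geq1$ with $p^s\Sigma=\Sigma$. The conditions for $0\le i<s$ hold at the generic point of $\Sigma$, hence on every sufficiently small open $U\subset\Sigma$. Choose $\mathbb F_q$ over which $A$ and $U$ are defined. By (III), there is $Q\in U$ with $p^sQ=\mathrm{Frob}_q^j(Q)$. Its orbit under $p^s$ is periodic and stays in $U$, so $Q$ is good.

Fix a good point $Q$. Let $\mathcal B'_m=[p^m]_*\mathcal O_A$, and let $\mathcal B_m\subset\mathcal B_m'$ be its maximal étale subalgebra. Define
$$h^i_m=\varprojlim_e\operatorname{Ext}^i(\mathcal B_m\otimes P_{-Q},F^e_*M').$$
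These groups form an inverse system in $m$.

**Lemma 3.2.** *We have $h^i_m=0$ for $i>c$, $\;h^c_0\ne0$, and $\varprojlim_mh_m^{c-1}=0$.*

*Proof.* We use (1). The transform of $\mathcal B_m\otimes P_{-Q}$ is supported at points $Q+t$ with $p^mt=0$. For $e\ge m$, the sheaf $V^{e*}N$ has projective dimension at most $c$ at these points. This proves the first assertion.

At $Q$ the sheaf $N$ has projective dimension exactly $c$, so $\operatorname{Ext}^c(N,k(Q))\ne0$. The transition maps between the groups $\operatorname{Ext}^c(V^{e*}N,k(Q))$ are surjective, by the condition on $V^*N/N$. This proves the second assertion.

For the third, first replace $\mathcal B_m$ by $\mathcal B'_m$. The transforms are then $\mathcal O_{Q+\hat A[p^m]}$, with surjective transition maps. For fixed $e$,
$$\varprojlim_m\operatorname{Ext}^{c-1}(V^{e*}N,\mathcal O_{Q+\hat A[p^m]})=\prod_{t\in\hat A[p^\infty](k)}\mathcal Ext^{c-1}(V^{e*}N,\mathcal O)^{\wedge}_{Q+t}.$$
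This is zero, because $V^{e*}N\subset V^{e'*}N$ for $e'\gg0$ and the latter has support of codimension $c$ at $Q+t$.

Since $\mathcal B'_m$ is purely inseparable over the étale algebra $\mathcal B_m$, the inclusion $F^{e*}\mathcal B_m\subset F^{e*}\mathcal B'_m$ splits for $e\gg0$. By adjunction, the Ext groups for $\mathcal B'_m$ then surject onto those for $\mathcal B_m$. Inverse limits of finite-dimensional vector spaces are exact, so the third assertion follows. ∎

### 3.4. Lifting to Witt vectors

Let $r$ be the order of $Q$, and put $\Delta=\varprojlim A[p^m](k)$. Let $A_m\to A$ be the fibre product of $[r]$ and $\operatorname{Spec}\mathcal B_m\to A$. It is étale, with group $A[r]\times\Delta/p^m$. Put $X'_m=X'\times_AA_m$.

Let $\chi$ be the Teichmüller lift of the character of $A[r]$ whose eigensheaf in $[r]_*\mathcal O_A$ is $P_Q$.

**Lemma 3.3.** *For some $m$, we have $H^c(X'_m,W\omega)^\chi\otimes\mathbb Q\ne0$.*

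*Proof.* Fix a finite affine cover of $A$. Let $\mathcal C_m$ be the $\chi$-part of the Čech complex of $\mathcal W$ for the induced cover of $A_m$. By (5) and the self-duality of $\mathcal B_m$,
$$H^i(\mathcal C_m/p)=h^i_m,$$
and the transition maps are induced by traces. These spaces are finite-dimensional, so $H^i(\mathcal C_m)$ is finitely generated over $W(k)$.

By Lemma 3.2, $H^i(\mathcal C_m)=0$ for $i>c$, and $H^c(\mathcal C_0)\ne0$. Moreover $h_m^{c-1}$ surjects onto $H^c(\mathcal C_m)[p]$, so $\varprojlim_m H^c(\mathcal C_m)$ has no $p$-torsion.

Let $m'\ge m$. The Witt ring of an affine étale Galois cover contains an element of trace one. Hence the terms of $\mathcal C_{m'}$ are cohomologically trivial for $p^m\Delta/p^{m'}\Delta$, and the trace identifies their coinvariants with the terms of $\mathcal C_m$. Since $c$ is the top cohomological degree,
$$H^c(\mathcal C_{m'})_{p^m\Delta}=H^c(\mathcal C_m).\tag{6}$$

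Choose $q=p^s$, with $r\mid q-1$, such that $h$, the action of $G$, the points of $A[r]$ and the affine cover are defined over $\mathbb F_q$. The operator $C^s$ is bijective and semilinear on $H^c(\mathcal C_m)$. By Lang's theorem, its fixed module $H_m$ is a $W(\mathbb F_q)$-form of $H^c(\mathcal C_m)$.

Put $\mathbf H=\varprojlim H_m$. By (6), its coinvariants under $p^m\Delta$ are $H_m$. So $\mathbf H$ is a nonzero, finitely generated, $p$-torsion-free $\mathbb Z_p[[\Delta]]$-module.

The Galois group of $\mathbb F_q$ acts on $\mathbf H$, compatibly with its action on $\Delta$. Frobenius acts semisimply on $\Delta\otimes\mathbb Q$, with Weil numbers of weight one as eigenvalues. By (IV), the support of $\mathbf H\otimes\overline{\mathbb Q}_p$ contains a character of finite order. Hence $H_m\otimes\mathbb Q\ne0$ for some $m$.

Finally, by (II), $H^c(\mathcal C_m)\otimes\mathbb Q$ is the $G$-invariant part of $H^c(X'_m,W\omega)^\chi\otimes\mathbb Q$. ∎

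### 3.5. End of the proof of Theorem 3.1

The group in Lemma 3.3 is the slope $n$ part of $H^{n+c}_{\rm crys}(X'_m)^\chi\otimes\mathbb Q$ [Il, II.3.5]. By Poincaré duality, the $\chi^{-1}$-part of $H^{n-c}_{\rm crys}(X'_m)\otimes\mathbb Q$ has a Frobenius eigenvalue that is a $p$-adic unit.

Fix, independently of $Q$, an isomorphism between an algebraic closure of $W(k)[1/p]$ and $\overline{\mathbb Q}_\ell$. Enlarge $\mathbb F_q$ so that the deck transformations of $X'_m$ are defined over it. By Katz–Messing [KM], applied to $X'_m$ and its twists by deck transformations, the same eigenvalue occurs in the $\chi^{-1}$-part of $H^{n-c}(X'_m,\overline{\mathbb Q}_\ell)$. Choose an eigenvector $v$ for it that is also an eigenvector for the deck group.

The class $v$ restricts nontrivially to every dense open subset of $X'_m$. Indeed, by alterations and weights, the kernel of such a restriction is spanned by Gysin images from smooth projective varieties of smaller dimension. After a finite extension of $\mathbb F_q$, all Frobenius eigenvalues on this kernel are therefore divisible by $q$.

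By the decomposition theorem [BBD],
$$Rh_*\overline{\mathbb Q}_\ell[n]=\mathcal K\oplus\mathcal K',$$
where $\mathcal K$ is an intersection complex on $a(X)$ defined over a finite field, and $\mathcal K'$ is supported on a proper closed subset of $a(X)$. The class $v$ cannot come from $\mathcal K'$ alone. Hence
$$H^{-c}(A,\mathcal K\otimes\mathcal L)\ne0$$
for a rank one local system $\mathcal L$ of finite order whose prime-to-$p$ part corresponds, by Kummer theory, to $P_{\pm Q}$.

The sheaf $\mathcal K$ does not depend on $Q$. By (V), all good points therefore lie in finitely many fibres of maps $\hat A\to\hat A_j$ with $\dim A_j\ge c$. These fibres are translates of abelian subvarieties of codimension at least $c$. Good points are dense in $\Sigma$, which has codimension $c$, so $\Sigma$ is one of these fibres. It contains a point of order prime to $p$, namely any good point. ∎

**Proof of Theorem C over $\overline{\mathbb F}_p$.** By (3), some component of $Z(M_X)$ contains $0$. By Theorem 3.1, it lies in an abelian subvariety $T\subset V^0(a_*\omega_X)$. By Lemma 2.1, $a(X)$ is stable under $\ker(A\to\hat T)$. Hence $T\supset\operatorname{Pic}^0(A/A_0)$. ∎

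## 4. Proof of Theorem A over $\overline{\mathbb F}_p$

Let $k=\overline{\mathbb F}_p$, let $a:X\to A$ be the Albanese morphism, and assume the hypotheses of Theorem A. We use three standard properties of $a$.

* It factors through no nontrivial isogeny.
* Pullback is injective on $\hat A(k)$ and on $H^1(A,\mathcal O_A)$, because $\hat A=(\operatorname{Pic}^0_X)_{\rm red}$.
* Pullback is injective on $H^0(A,\Omega_A^1)$, by Igusa's theorem [Se, Théorème 4].

Put $M=M_X$. For a divisor $D$ on $X$, write $D+\alpha$ for $D+a^*P_\alpha$, and $V^0(D)$ for $V^0(a_*\mathcal O_X(D))$.

By (3), there is a nonzero $\eta\in H^0(K_X)$. Put $R=\operatorname{div}\eta$. If $D_{\pm}\in|K_X\pm\alpha|$, then $P_2(X)=1$ gives
$$D_++D_-=2R.\tag{7}$$
As observed in [EL], it follows that the set $S=V^0(K_X)\cap-V^0(K_X)$ is finite.

### Step 1. The map $a$ is surjective and $Z(M)=\{0\}$

By Theorem 3.1, each component of $Z(M)$ lies in a coset $Q+T\subset V^0(K_X)$, with $Q$ of order prime to $p$. By Lemma 2.1, $N(M)$ has an associated point in $-Q+T$. Its closure lies in $S$, so it is a closed point.

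Multiplying this point by a suitable power of $p$, we obtain an associated point of order prime to $p$, still in $-Q+T$. Lemma 2.1 for the zero subvariety shows that $a$ is surjective and that this point is $0$. Therefore $Q+T=T\subset S$, and so $T=0$.

### Step 2. The extension $k(X)/k(A)$ is purely inseparable

This step is the homogeneous bundle argument of [HPZ]. By Step 1, $N(M)$ has finite length, so it is the transform of a homogeneous bundle $\mathcal E$. By generic vanishing, $\Phi(M)\to V^{e*}\Phi(M)$ factors through $N(M)$ for $e\gg0$. Thus $C^e$ factors as $F^e_*M\to\mathcal E\to M$. Dually, the inclusion
$$b_*\mathcal O_Y\subset b_*\mathcal O_Y^{1/p^e}$$
factors through $\mathcal E^\vee$.

Choose an isogeny $A_1\to A$ trivializing $\mathcal E$ [HPZ, Lemma 1.3]. Let $Y_1$ be the normalization of $A$ in a compositum of $k(X)^{1/p^e}$ and $k(A_1)$. The induced map from the trivial bundle $\mathcal E^\vee_{Y_1}$ to $\mathcal O_{Y_1}$ is given by constants. Hence $k(X)\subset k(A_1)$.

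The separable closure of $k(A)$ in $k(X)$ therefore defines an étale isogeny through which $a$ factors. This isogeny is trivial, which proves the claim.

Fix $e$ with $k(X)\subset\mathbb L:=k(A)^{1/p^e}$. For $j\ge e$, let $\mathcal A_j=F^j_*\mathcal O_A$. This is a homogeneous bundle and a $b_*\mathcal O_Y$-algebra. Let
$$\mu_j:\mathcal A_j^\vee=F^j_*\omega_A\longrightarrow b_*\omega_Y$$
be dual to the inclusion $b_*\mathcal O_Y\subset\mathcal A_j$.

The trace $M\to\omega_A$ is surjective, since its image is a nonzero Cartier submodule. As $C^j=\mu_j\circ F^j_*\operatorname{Tr}$, we obtain
$$\operatorname{im}\mu_j=M\subset a_*\omega_X.\tag{8}$$

### Step 3. A quotient of $A$ over which $R$ is vertical

From now on, let $T\subset\hat A$ be the largest abelian subvariety contained in $V^0(mK_X)$ for some $m\ge1$, and fix such an $m$. There is a largest one because sections can be multiplied. Let $f:A\to B=\hat T$ be the dual map, and let $\zeta$ be the generic point of $B$.

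We claim that $\eta$ has no zeros on $Y_\zeta$. Let $R_1$ be a component of $R$ that is not contracted by $a$, and let $\tilde R_1$ be its normalization.

The residue maps $a_*\omega_X(R_1)$ onto a Cartier module of rational forms on $\tilde R_1$. This module generically contains all such forms, so it contains $M_{\tilde R_1}$. Thus
$$Z(M_{\tilde R_1})\subset V^0(K_X+R_1)\subset V^0(2K_X).$$
By (3), some component of $Z(M_{\tilde R_1})$ contains $0$. Multiplying sections shows that the abelian subvariety it generates lies in $T$. By Lemma 2.1, the divisor $a(R_1)$ is stable under $\ker f$, so it does not dominate $B$. This proves the claim.

Every homogeneous bundle decomposes as $\mathcal E=\bigoplus_\gamma\mathcal E_\gamma$, where $\mathcal E_\gamma$ is an iterated extension of copies of $P_\gamma$. For a coset $\delta\in\hat A/T$, put $\mathcal E^\delta=\bigoplus_{\gamma\in\delta}\mathcal E_\gamma$. The bundle $P_\gamma$ has no sections on the generic fibre $A_\zeta$ when $\gamma\notin T$. Hence:

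> $(*)$ Every map between restrictions of homogeneous bundles to $A_\zeta$ respects the decomposition by cosets.

### Step 4. We have $S\cap T=\{0\}$

Let $\alpha\in S\cap T$ and $D\in|K_X+\alpha|$. By (7), $\operatorname{Supp}D\subset\operatorname{Supp}R$. We first show that
$$T\subset V^0(K_X+D_{\rm red}).\tag{9}$$

Choose $j$ with $p^jD_{\rm red}\ge mD$. For $\beta\in T$, there is a nonzero rational section $u$ of $a^*P_\beta$ with $\operatorname{div}u\ge-mD$. By Step 3, $u$ is regular on $Y_\zeta$, and hence it vanishes nowhere there. Using (8), consider the composite
$$\mathcal E:=F^j_*(\mathcal A_e^\vee\otimes P_{-\beta})\xrightarrow{\,u\mu_e\,}F^j_*a_*\omega_X(mD)\xrightarrow{\,C^j\,}a_*\omega_X(D_{\rm red}).$$

Over $A_\zeta$, multiplication by $u$ identifies $\mathcal E$ with $\mathcal A_{e+j}^\vee$, and identifies this composite with $\mu_{e+j}$. The map $\mu_{e+j}$ is nonzero on the unipotent summand, because $1\in b_*\mathcal O_Y$.

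By $(*)$, the composite is nonzero on $\mathcal E_{-\gamma}$ for some $\gamma\in T$. Filtering $\mathcal E_{-\gamma}$ by copies of $P_{-\gamma}$ gives $\gamma\in V^0(K_X+D_{\rm red})$. Since $\gamma\in\operatorname{Supp}\Phi(\mathcal E)$, we also have $p^{e+j}\gamma=p^e\beta$. So $p^{e+j}$ maps the closed set $T\cap V^0(K_X+D_{\rm red})$ onto $T$. This proves (9).

Write $D-R=D'-D''$ with $D',D''$ effective and without common components. By (7), $D'\le R$, and therefore $D-D_{\rm red}\ge D'$. Adding $D-D_{\rm red}$ to the divisors supplied by (9), we obtain for every $\beta\in T$ a divisor
$$G_\beta\in|2K_X+\beta|\qquad\text{with}\qquad G_\beta\ge D'.$$
Thus $G_\beta-D'+D''$ belongs to $|2K_X+\beta-\alpha|$.

The point $\alpha$ is torsion. By semicontinuity, for general $\beta\in T$ each system $|2K_X+\beta-i\alpha|$ has only one member. Hence
$$G_{\beta-i\alpha}=G_\beta-i(D'-D'')\qquad(i\ge0).$$
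Taking $i$ to be the order of $\alpha$ gives $D=R$, so $\alpha=0$.

### Step 5. A grading of $k(X)$

Put $\mathcal A=\mathcal A_e$, and denote its unipotent summand by $\mathcal U$. The decomposition of $\mathcal A$ as a homogeneous bundle is an algebra grading. At the generic point it gives $\mathbb L=\bigoplus_\gamma\mathbb L_\gamma$. Write $y_\gamma$ for the components of $y\in\mathbb L$. By (8),
$$y\in k(X),\ y_\gamma\ne0\quad\Longrightarrow\quad\gamma\in V^0(K_X).\tag{10}$$

Over $A_\zeta$, Step 3 gives a map $\eta^{-1}\mu_e:\mathcal A^\vee\to b_*\mathcal O_Y\subset\mathcal A$ whose generic image is $k(X)$. By $(*)$, the field $k(X)$ is graded by cosets:
$$k(X)=\bigoplus_{\delta\in\hat A/T}k(X)^\delta.$$

Let $L$ be the subfield of degree zero. For $y,y'\in L$, (10) and Step 4 give $(yy')_0=y_0y'_0$. Hence $y\mapsto y_0$ is a $k(A)$-algebra homomorphism $L\to\mathbb L$. Since $L/k(A)$ is purely inseparable, this homomorphism is the inclusion. So $L\subset\mathbb L_0$, and $L$ is the image of $k(X)$ under the projection to $\mathbb L_0$.

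### Step 6. We have $L=k(A)$

The map $\psi:A'=\operatorname{Spec}\mathcal U\to A$ is an isogeny whose kernel $\Gamma$ is infinitesimal and unipotent. Indeed, $A'$ is the quotient of $\operatorname{Spec}\mathcal A$ by the multiplicative part of the kernel of $\operatorname{Spec}\mathcal A\to A$.

Let $H=\mathcal O(\Gamma)$, a local Artin algebra, so that $\psi^*\mathcal U=\mathcal O_{A'}\otimes H$. The group $\Gamma$ acts on functions by $(g\cdot y)(x)=y(x+g)$.

Let $E\subset H$ be the smallest subspace such that the map
$$\psi^*b_*\mathcal O_Y\to\psi^*\mathcal A\to\psi^*\mathcal U=\mathcal O_{A'}\otimes H$$
lands in $\mathcal O_{A'}\otimes E$. Then $E$ is the space of matrix coefficients of the elements of $L$, so it is translation invariant. The generic image of this map is the algebra $\mathbb L_0\otimes_{k(A)}L$. Taking fibres at general points of $A'$ shows that **$E$ is spanned by subalgebras of $H$**.

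Put $X''=X\times_AA'$. For $j=1,2$, let $\mathcal S_j$ be the space of sections of the pullback of $\mathcal O_X(jR)$ to $X''$. We view these spaces inside $k(X)\otimes_{k(A)}\mathbb L_0$. They satisfy
$$\mathcal S_1\subset\mathcal S_2,\qquad\mathcal S_1\mathcal S_1\subset\mathcal S_2,\qquad\mathcal S_2^\Gamma=H^0(X,2R)=k.$$

Restriction to the fibre over a smooth point of $X\setminus R$ gives an equivariant map $\mathrm{ev}:\mathcal S_2\to H$ that respects products. Its kernel has no nonzero invariants. Since $\Gamma$ is unipotent, $\mathrm{ev}$ is injective.

Each $\lambda\in E^\vee$ defines a map $\psi^*b_*\mathcal O_Y\to\mathcal O_{A'}$ that extends to $\psi^*\mathcal A$. By (8), it is a section of $\psi^*a_*\omega_X$. Dividing by $\eta$, we obtain a map $E^\vee\to\mathcal S_1$, which is injective by the minimality of $E$. It is equivariant for the action $(g\lambda)(u)=\lambda(u(\,\cdot+g))$ on $E^\vee$.

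The matrix coefficients of this action span $E$. A translation invariant subspace of $H$ equals its own space of matrix coefficients, so $\mathrm{ev}(E^\vee)=E$. Inverting $\mathrm{ev}$ gives an equivariant map $\sigma:E\to\mathcal S_1$. Injectivity of $\mathrm{ev}$ on $\mathcal S_2$ yields
$$\sigma(1)=1,\qquad\sigma(u)\sigma(v)=\sigma(uv)\quad\text{whenever }u,v,uv\in E.$$

Let $\nu:k(X)\otimes_{k(A)}\mathbb L_0\to\mathbb L$ be multiplication. On a subalgebra of $H$ contained in $E$, the map $\nu\sigma$ is a homomorphism to a field, so it kills the nilpotent maximal ideal. These subalgebras span $E$. Hence
$$\nu\sigma(u)=u(0)\qquad(u\in E).\tag{11}$$

Suppose $E\ne k$. An invariant vector of $E/k$ lifts to a nonzero additive character $z\in E$. On an affine cover $\{U_i\}$ of $A$, choose $y_i\in\mathcal U(U_i)$ with $g\cdot y_i=y_i+z(g)$. The cocycle $(y_i-y_j)$ defines a class $\xi\in H^1(A,\mathcal O_A)$. This class is nonzero, since otherwise $A'$ would have a nonconstant regular function.

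The element $\sigma(z)-1\otimes y_i$ is $\Gamma$-invariant, so it lies in $k(X)\otimes1$. Applying $\nu$ and (11) gives $y_i\in k(X)$. As $y_i$ is integral over $\mathcal O(U_i)$, it is regular on $a^{-1}(U_i)$. Thus $a^*\xi=0$, a contradiction.

So $E=k$. This means that $L$ is $\Gamma$-invariant, that is, $L=k(A)$.

### Step 7. The map $a$ is separable

By Step 6, each nonzero $k(X)^\delta$ is one-dimensional over $k(A)$. Take $0\ne y\in k(X)^\delta$. Then
$$1=\sum_{\gamma\in\delta}y_\gamma\,(y^{-1})_{-\gamma},$$
so (10) provides some $\gamma\in S\cap\delta$.

Choose $0\ne s_\gamma\in H^0(K_X+\gamma)$ and put $g_\gamma=s_\gamma/\eta$. This is a rational section of $a^*P_\gamma$, and by (7) its divisor is supported on $R$. Over $A_\zeta$ it defines a map $P_{-\gamma}\to b_*\mathcal O_Y\subset\mathcal A$. By $(*)$, the generic image of this map is $k(X)^{-\delta}$. So the $g_\gamma$, written in rational trivializations of the $P_\gamma$ on $A$, generate $k(X)$ over $k(A)$.

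Every $P_\gamma$ admits a regular connection $\nabla$. Let $\mathcal V$ be the $k$-vector space of rational $1$-forms on $X$ spanned by $a^*H^0(A,\Omega^1_A)$ and the forms $\nabla g_\gamma/g_\gamma$. Then $\mathcal V$ spans $\Omega^1_{k(X)/k}$ over $k(X)$.

In codimension one, the elements of $\mathcal V$ have at most logarithmic poles, all along $R$. Hence their $n$-fold wedge products lie in
$$H^0(K_X+R_{\rm red})=k\eta,$$
where the equality follows from $P_2(X)=1$.

Choose a $k(X)$-basis of $\Omega^1_{k(X)/k}$ inside $\mathcal V$. By Cramer's rule, every element of $\mathcal V$ has constant coordinates in this basis. So $\dim_k\mathcal V=n$. By Igusa's theorem, $a^*H^0(A,\Omega_A^1)$ already has dimension $n$, and therefore equals $\mathcal V$.

Thus $a$ is separable. By Step 2, it is birational. ∎

## 5. Arbitrary ground fields

**Proof of Theorem A.** Spread out the Stein factorization $X\to Y\to A$ over an integral $\mathbb F_p$-scheme of finite type, with a section of the model of $Y$. Shrink the base so that the models are flat and the following hold at every geometric point $s$:

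* $X_s$ and $Y_s$ are normal and integral;
* $X_s\to Y_s$ is birational, and $Y_s\to A_s$ is finite;
* $P_2(X_s)=1$.

Take $s$ with residue field $\overline{\mathbb F}_p$. By §4, $X_s\to\operatorname{Alb}X_s$ is birational. The induced map $\operatorname{Alb}X_s\to A_s$ is generically finite, hence finite. Therefore $Y_s\cong\operatorname{Alb}X_s$.

The model of $Y$ is then smooth over a neighbourhood of $s$. A smooth projective family over a connected base, with a section and one abelian fibre, is an abelian scheme [MFK, Theorem 6.14]. So $Y$ is an abelian variety, and the universal property of the Albanese morphism gives $Y=A$. ∎

**Proof of Theorem C.** Suppose the asserted nonvanishing fails for some $P$. Spread out $X$, $a$, $A_0$ and $P$. On a dense open subset of the base, the geometric fibres are normal, the maps remain generically finite, the dimension of the stabilizer of the image is constant, and the cohomology group still vanishes. A fibre over $\overline{\mathbb F}_p$ then contradicts the case proved in §3. ∎

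**Proof of Corollary B.** The three conditions are birational invariants of smooth projective varieties, and they hold for ordinary abelian varieties.

Conversely, Baudin [B4, Theorem D] proved that $S^0(X,\omega_X)\ne0$ and $P_2(X)=1$ imply that the Albanese morphism is surjective and that $\operatorname{Alb}X$ is ordinary. The equality $b_1(X)=2\dim X$ makes the Albanese morphism generically finite, so Theorem A applies. ∎

## References

[B1] J. Baudin, *Generic vanishing theory in positive characteristic*, arXiv:2507.00771.

[B2] J. Baudin, *A Grauert–Riemenschneider vanishing theorem for Witt canonical sheaves*, arXiv:2506.14647.

[B3] J. Baudin, *On the Euler characteristic of weakly ordinary varieties of maximal Albanese dimension*, arXiv:2507.01797.

[B4] J. Baudin, *Effective characterization of ordinary abelian varieties, and beyond*, arXiv:2510.19706.

[BM] J. Baudin, G. Martin, *Enriques' characterization of Abelian surfaces in positive characteristic*, arXiv:2605.20010.

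[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BB] M. Blickle, G. Böckle, *Cartier modules: finiteness results*, J. Reine Angew. Math. 661 (2011).

[BST] M. Blickle, K. Schwede, K. Tucker, *F-singularities via alterations*, Amer. J. Math. 137 (2015).

[CH] J. A. Chen, C. D. Hacon, *Characterization of abelian varieties*, Invent. Math. 143 (2001).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[EL] L. Ein, R. Lazarsfeld, *Singularities of theta divisors and the birational geometry of irregular varieties*, J. Amer. Math. Soc. 10 (1997).

[EK] H. Esnault, M. Kerz, *Étale cohomology of rank one ℓ-adic local systems in positive characteristic*, arXiv:1908.08291.

[Fe] E. Ferrari, *An Enriques classification theorem for surfaces in positive characteristic*, Manuscripta Math. 160 (2019).

[FFK] A. Forey, J. Fresán, E. Kowalski, *Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution*, arXiv:2109.11961.

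[HP] C. D. Hacon, Zs. Patakfalvi, *Generic vanishing in characteristic p>0 and the characterization of ordinary abelian varieties*, Amer. J. Math. 138 (2016).

[HPZ] C. D. Hacon, Zs. Patakfalvi, L. Zhang, *Birational characterization of abelian varieties and ordinary abelian varieties in characteristic p>0*, Duke Math. J. 168 (2019); arXiv:1703.06631.

[Il] L. Illusie, *Complexe de de Rham–Witt et cohomologie cristalline*, Ann. Sci. École Norm. Sup. 12 (1979).

[KM] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

[Mu] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

[MFK] D. Mumford, J. Fogarty, F. Kirwan, *Geometric Invariant Theory*, 3rd ed., Springer, 1994.

[Pa] G. Pareschi, *Basic results on irregular varieties via Fourier–Mukai methods*, MSRI Publ. 59 (2012).

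[Se] J.-P. Serre, *Morphismes universels et différentielles de troisième espèce*, Séminaire Chevalley 4 (1958–59), exp. 11.

[Va] Y. Varshavsky, *Intersection of a correspondence with a graph of Frobenius*, J. Algebraic Geom. 27 (2018).

[We] R. Weissauer, *Vanishing theorems for constructible sheaves on abelian varieties over finite fields*, Math. Ann. 365 (2016).
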